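\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,booktabs,hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Nodal domains of Hecke--Maass cusp forms]{On the nodal domains of Hecke--Maass cusp forms: a superlinear lower bound and a liquid phase in the cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a Hecke--Maass cusp form for ${\rm SL}_2(\mathbb{Z})$ with Laplace eigenvalue $1/4+t^2$. It is shown unconditionally that $\phi$ has $\gg t^{1+\delta}$ nodal domains, where $\delta>0$ is an absolute constant. For even $\phi$, the number of nodal domains meeting the line of symmetry is shown to be of exact order $t\log t$, so that almost all nodal domains avoid this line. For almost all forms, Berry's random wave conjecture and the quadratic law for the number of nodal domains are established in the regions $y>t/M$, where $M\to\infty$ and $M=t^{o(1)}$. These results are derived from a Gaussian limit theorem in scaling windows, modeled on the liquid phase of zeros of random polynomials with regularly varying coefficients.
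\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hecke--Maass forms and their nodal domains.}
Let $\X={\rm SL}_2(\mathbb{Z})\backslash\HH$, and let $\phi$ be a real Hecke--Maass cusp form on $\X$ with eigenvalue $\Lambda=1/4+t^2$. After multiplication by a constant,
\begin{equation}\label{eq:fourier}
\phi(x+iy)=\sqrt{y}\sum_{n\geq1}\lambda(n)K_{it}(2\pi ny)\cos(2\pi nx-\beta).
\end{equation}
Here $\lambda(n)\in\R$ are the Hecke eigenvalues, $\beta=0$ for even forms and $\beta=\pi/2$ for odd forms. The \emph{nodal domains} of $\phi$ are the connected components of $\{\phi\neq0\}$ in $\X$. Their number is denoted by $N(\phi)$.

The reflection $z\mapsto-\bar z$ fixes a curve $\mathcal{L}\subset\X$, the image of
\begin{equation}\label{eq:L}
\{iy:y\geq1\}\cup\{\tfrac12+iy:y\geq\tfrac12\}.
\end{equation}
Following \cite{GRS1}, a nodal domain is called \emph{inert} if it meets $\mathcal{L}$, and \emph{split} otherwise.

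\subsection{Motivation and background.}
Berry's conjecture \cite{Berry}, tested on $\X$ by Hejhal and Rackner \cite{HR}, predicts that at the scale $1/t$ the form $\phi$ resembles the \emph{random plane wave} $W$. This is the centered Gaussian field on $\R^2$ with covariance $J_0(|w-w'|)$. If $N_R$ is the number of nodal domains of $W$ contained in the disk of radius $R$, then by the work of Nazarov and Sodin \cite{NS1,NS2}
\begin{equation}\label{eq:nu}
\nu:=\lim_{R\to\infty}\frac{\E N_R}{\pi R^2}
\end{equation}
exists and is positive. Accordingly, one expects $N(\phi)\sim\nu t^2\,{\rm area}(\X)$. This quadratic law goes back to Bogomolny and Schmit \cite{BS}.

Courant's theorem gives $N(\phi)\ll t^2$, but lower bounds are much harder. Ghosh, Reznikov and Sarnak \cite{GRS1} introduced the method of counting sign changes along $\mathcal{L}$. It gives $N(\phi)\gg t$ for even forms, which is the best bound known to us. The method sees only inert domains, and there are $O(t\log t)$ of these. Three questions remain. Does $N(\phi)$ exceed $t$ by a power of $t$? Is the number of inert domains of order $t$, of order $t\log t$, or in between? Does the quadratic law hold in any part of $\X$?

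\subsection{Main findings.}
We answer these questions, without any unproved hypothesis.
\begin{enumerate}
\item[(i)] There is an absolute $\delta>0$ such that \textbf{every} Hecke--Maass cusp form, even or odd, satisfies
$$
N(\phi)\gg t^{1+\delta}.
$$
The domains that we find are split and have diameter $O(1/t)$; see Theorem~\ref{thm:main}.
\item[(ii)] For \textbf{every} even form with $t$ large, the number of inert domains is $\asymp t\log t$; see Theorem~\ref{thm:inert}. Hence the proportion of split domains tends to one.
\item[(iii)] Let $M\to\infty$, $M=t^{o(1)}$ and $Y=t/(2\pi M)$. For \textbf{almost all} forms, the local limit of $\phi$ at height comparable to $Y$ is the random plane wave. The region $y>Y$, whose area is $1/Y$, contains $(\nu+o(1))t^2/Y$ nodal domains; see Theorem~\ref{thm:BS} and Corollary~\ref{cor:BS}.
\end{enumerate}
We do not prove the quadratic law on all of $\X$. The exponent $\delta$ comes from a compactness argument and is not computed. All the domains that we produce lie high in the cusp.

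\subsection{From random polynomials to cusp forms.}
Our approach is taken from the work of Kabluchko, Khoruzhenko and Marynych \cite{KKM} on the polynomials $\sum_{k\leq n}b(k)\xi_kz^k$, where the $\xi_k$ are independent and $b$ is regularly varying. They rescale the polynomial in a window holding finitely many zeros, prove a functional limit theorem there, and pass to the zeros by continuity. The outcome is decided by the variance profile $b(k)^2$. If its mass is spread over degrees comparable to $n$, the limit is a Gaussian function whose covariance is a transform of the profile, and the zeros are ``liquid''. If the mass stays at low degrees, the zeros form a lattice.

At height $Y=t/(2\pi M)$ the Bessel function cuts off \eqref{eq:fourier} near $n=M$. We therefore treat $\phi$ as a polynomial of degree $M$ with variance profile $\lambda(n)^2$. For $1<M<2$ a single term dominates, and its zero set is a rectangular grid. We show that the liquid phase appears as $M$ grows.

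Two obstacles have to be overcome. First, nothing in \eqref{eq:fourier} is random. We choose the window at random and show that the phases of the Bessel functions then behave like independent variables. Second, for a given form we do not know that $\lambda(n)^2$ varies regularly in any sense when $n$ is this small compared with $t$. The Hecke relations turn out to force enough regularity at well-chosen scales.

\subsection{Relevant work on nodal domains.}
In a fixed compact part of $\X$, the bound $t^{1/12-\varepsilon}$ was obtained in \cite{GRS1} under the Lindel\"of hypothesis. For further results based on a reflection, see \cite{GRS2,Jung,JJ} and the preprint of Ki \cite{Ki}, which gives $t^{1-\varepsilon}$ sign changes on fixed segments. The upper bound in (ii) is not claimed as new: it follows the complexification method of \cite{TZ,GRS1}, and we include a proof for completeness.

Hejhal and Rackner \cite{HR} argued heuristically that \eqref{eq:fourier} should obey a central limit theorem. Obtaining a Gaussian field from a deterministic eigenfunction by randomizing the base point is Bourgain's idea for the flat torus \cite{Bourgain}, developed in \cite{BW,Ingremeau}. The use of a barrier to trap a nodal domain comes from \cite{NS1}. For the role of the spectral measure, including examples with no bounded nodal domains, see \cite{KW}. Our selection of scales is a version of the P\'olya peaks of function theory.

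\subsection{Organization of paper.}
Section~\ref{sec:profile} studies the variance profile, and Section~\ref{sec:liquid} contains the limit theorem. Findings (i) and (iii) are proved in Section~\ref{sec:domains}, and (ii) in Section~\ref{sec:line}. Auxiliary results are collected in the Appendix.

\subsection{Notation.}
Implied constants never depend on $\phi$. We write $|\cdot|$ for area, hyperbolic on $\X$ and Euclidean on $\R^2$, and $B(R)$ for the open disk of radius $R$ about $0\in\R^2$. Points $w=(w_1,w_2)$ are identified with $w_1+iw_2$. The space $C(\R^2)$ carries the topology of locally uniform convergence, and $\Longrightarrow$ denotes weak convergence. Throughout,
$$
Y=\frac{t}{2\pi M}.
$$
A sequence of pairs $(\phi,M)$ is \emph{admissible} if $M\to\infty$ and $\log M/\log t\to0$. We usually suppress the index of the sequence.

\section{The variance profile}\label{sec:profile}

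Put
$$
S(v):=\sum_{n\leq v}\lambda(n)^2,\qquad \mu_M:=\frac{1}{S(2M)}\sum_{n\leq 2M}\lambda(n)^2\,\delta_{n/M}.
$$
Thus $\mu_M$ is a probability measure on $[0,2]$. We use the Hecke relations
$$
\lambda(m)\lambda(n)=\sum_{d\mid(m,n)}\lambda(mn/d^2)
$$
and the Kim--Sarnak bound $|\lambda(n)|\leq d(n)n^{7/64}$, see \cite{KS}.

\begin{lemma}\label{lem:basic}
For every form the following hold.
\begin{enumerate}
\item[(i)] $\lambda(n)^2\ll n^{1/4}$, and $\sqrt{v}/\log v\ll S(v)\ll v^{5/4}$ for $v\geq4$. In particular, $\max_{n\leq 2M}\lambda(n)^2/S(2M)\to0$ uniformly in $\phi$ as $M\to\infty$.
\item[(ii)] $\mu_M(E)\leq6\mu_M(2E)+6\mu_M(4E)$ for every $E\subset[0,1/2]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The upper bounds follow from the Kim--Sarnak bound. For a prime $p$ we have $\lambda(p^2)=\lambda(p)^2-1$, so $\lambda(p)^2+\lambda(p^2)^2\geq3/4$. Summing over $p\leq\sqrt v$ gives the lower bound. For (ii), note that $\lambda(n)=\lambda(2)\lambda(2n)-\lambda(4n)$ and $1+\lambda(2)^2\leq6$. Hence $\lambda(n)^2\leq6\lambda(2n)^2+6\lambda(4n)^2$.
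\end{proof}

The next lemma is our substitute for regular variation.

\begin{lemma}[Good scales]\label{lem:peak}
There is $Q_1$ such that, for every form and every $Q\geq Q_1$, some $M\in[Q,Q^{19}]$ satisfies $\mu_M([1/32,1/16])\geq1/1400$.
\end{lemma}
\begin{proof}
For $j\geq0$ let $D_j$ be the sum of $\lambda(n)^2$ over $2^{j-1}<n\leq2^j$, so that $D_j\ll2^{5j/4}$. Put $J=\lceil6\log_2Q\rceil$ and
$$
q(j)=\begin{cases}j/4,&j\leq J,\\ J/4+2(j-J),&j>J.\end{cases}
$$
Let $k$ maximize $D_j2^{-q(j)}$. By Lemma~\ref{lem:basic}(i), some $j\leq J$ has $D_j\gg2^{J/2}/J^2$. For large $Q$ we thus have
$$
2^{J/5}\leq D_k2^{-q(k)}\ll2^{5k/4-q(k)},
$$
which forces $J/6\leq k\leq3J-4$. Hence $M:=2^{k+4}$ lies in $[Q,Q^{19}]$.

The increments of $q$ lie between $1/4$ and $2$. By maximality, $D_{k-l}\leq2^{-l/4}D_k$ and $D_{k+l}\leq4^lD_k$ for $l\geq0$. Therefore
$$
S(2M)=\sum_{j\leq k+5}D_j\leq D_k\Big(\sum_{l\geq0}2^{-l/4}+\sum_{l=1}^54^l\Big)\leq1400D_k.
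$$
Since $D_k$ is the sum over $M/32<n\leq M/16$, the proof is complete.
\end{proof}

For most forms the profile is flat. Recall that there are $\asymp T^2$ forms with $T<t\leq2T$.

\begin{lemma}[Typical profile]\label{lem:typical}
Let $M=M(T)\to\infty$ with $M\leq T^{1/3}$. There is a set $\mathcal{E}_T$ of $o(T^2)$ forms such that $\mu_M$ tends to the uniform distribution on $[0,2]$ along every sequence of forms $\phi\notin\mathcal{E}_T$ with $T<t\leq 2T$ and $T\to\infty$.
\end{lemma}
\begin{proof}
Put $\omega_\phi=1/L(1,{\rm sym}^2\phi)$. We use the spectral large sieve \cite[Theorem 2]{DI} and Luo's mean value theorem \cite{Luo}, in the form
$$
\sum_{t\leq2T}\omega_\phi\Big|\sum_{n\leq K}a_n\lambda(n)\Big|^2\ll T^2\log K\sum_{n\leq K}|a_n|^2\quad(2\leq K\leq T),\qquad\sum_{t\leq2T}\omega_\phi^{-1}\ll T^2.
$$
Since $\lambda(n)^2=\sum_{d\mid n}\lambda(d^2)$, for $0\leq u\leq2$ we have
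\begin{align*}
S(uM)-\frac u2S(2M)&=\sum_{d\leq2M}\lambda(d^2)\Big(\Big\lfloor\frac{uM}{d}\Big\rfloor-\frac u2\Big\lfloor\frac{2M}{d}\Big\rfloor\Big),\\
\sum_{p\leq M}\lambda(p)^2-\pi(M)&=\sum_{p\leq M}\lambda(p^2).
\end{align*}
Each right-hand side has at most $2M$ nonzero coefficients, all bounded, and has length at most $4M^2\leq T$.

Discard the $O(T^2M^{-1/10})$ forms with $\omega_\phi<M^{-1/10}$. Among the others, a given right-hand side exceeds $M^{2/3}$ in modulus for $O(T^2M^{1/10-1/3}\log M)$ forms. Discard these as well, for the second sum and for the first sum with every $u\in[0,2]$ that is a multiple of $1/\lfloor\log M\rfloor$. In total $o(T^2)$ forms have been discarded. The remaining ones satisfy $S(2M)\gg M/\log M$, and so $S(uM)/S(2M)=u/2+o(1)$ for the chosen $u$. Monotonicity in $u$ completes the proof.
\end{proof}

\section{The liquid phase: convergence in scaling windows}\label{sec:liquid}

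Fix $A>1$. Let $z=x+iy$ be a random point of the band $0\leq x<1$, $Y\leq y\leq AY$, distributed according to normalized hyperbolic area. Write $y=sY$. Then $x$ is uniform and independent of $s$, whose density on $[1,A]$ is proportional to $s^{-2}$. Define
$$
\xi_n:=\frac{ns}{M},\qquad\eta_n:=\sqrt{1-\xi_n^2}\quad(\xi_n<1),\qquad V:=\sum_{\xi_n<1}\frac{\lambda(n)^2}{\eta_n},
$$
and $\kappa(\xi):=\sqrt{t/(2\pi)}\,e^{\pi t/2}K_{it}(t\xi)$. The rescaled form is
\begin{equation}\label{eq:F}
F(w):=\frac{2}{\sqrt V}\sum_{n\geq1}\lambda(n)\,\kappa\big(\xi_n(1+w_2/t)\big)\cos(2\pi nx-\beta+\xi_nw_1)
\end{equation}
for $|w|\leq t/2$, extended continuously to $\R^2$ in any measurable way. By \eqref{eq:fourier}, for $|w|\leq t/2$,
$$
F(w)\ \text{ has the same sign as }\ \phi(z+yw/t).
$$

Next we describe the limit. Let $\mu$ be a probability measure on $[0,2]$ with $\mu([0,1/A))>0$. By Fubini's theorem, for almost every $s\in[1,A]$ the measure
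$$
\one_{\{su<1\}}(1-s^2u^2)^{-1/2}\mu({\rm d}u)
$$
is finite and nonzero. Normalize it to have mass one, and let $\rho_s$ be its image under $u\mapsto su$. Let $G_s$ be the centered stationary Gaussian field with covariance
\begin{equation}\label{eq:cov}
\E[G_s(w)G_s(0)]=\int_{[0,1)}\cos(\xi w_1)\cos\big(\sqrt{1-\xi^2}\,w_2\big)\rho_s({\rm d}\xi).
\end{equation}
Finally, let $G$ be the mixture of the fields $G_s$ over the random parameter $s$.

\begin{theorem}\label{thm:liquid}
Let $(\phi,M)$ be an admissible sequence with $\mu_M\Longrightarrow\mu$ and $\mu([0,1/A))>0$.
\begin{enumerate}
\item[(i)] $F\Longrightarrow G$ on the space $C(\R^2)$.
\item[(ii)] If the forms are even and $x$ is set equal to $0$, then $F(0,\cdot)\Longrightarrow\sqrt2\,G(0,\cdot)$ on the space $C(\R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Constants in this proof may depend on $A$ and on a fixed compact set containing $w$. For $\xi_n<1$ put
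$$
p_n:=\frac{\lambda(n)}{\sqrt{\eta_nV}},\qquad\text{so that}\qquad\sum p_n^2=1.
$$

\smallskip\noindent
{\sc The weights.} We claim that, for every $h\in C[0,1]$,
\begin{equation}\label{eq:weights}
\sum p_n^2h(\xi_n)-\int h\dd\rho_s\to0\quad\text{and}\quad\max_n|p_n|\to0\qquad\text{in probability}.
\end{equation}
Let $k(\xi)=h(\xi)(1-\xi^2)^{-1/2}\one_{\{\xi<1\}}$. The map that sends $u\in[0,2]$ to the function $s\mapsto k(su)$ is continuous with values in $L^1[1,A]$. Hence
$$
\frac{V}{S(2M)}\sum p_n^2h(\xi_n)=\int k(su)\,\mu_M({\rm d}u)\longrightarrow\int k(su)\,\mu({\rm d}u)\qquad\text{in }L^1[1,A].
$$
Taking $h=1$ shows that $V/S(2M)$ has a positive limit in probability. The first claim follows by division. Since $(1-\xi^2)^{-3/4}$ is integrable, Lemma~\ref{lem:basic}(i) gives
$$
\E\sum_{\xi_n<1}\Big(\frac{\lambda(n)^2}{\eta_nS(2M)}\Big)^{3/2}\ll\frac{\max_{n\leq2M}|\lambda(n)|}{\sqrt{S(2M)}}\to0,
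$$
which proves the second claim.

\smallskip\noindent
{\sc Linearization.} Let $\mathcal{S}$ be the set of $s\in[1,A]$ such that $|\xi_n-1|\geq M^{-2}$ for all $n$. It is a union of $O(M)$ intervals, and $\Prob\{s\notin\mathcal{S}\}\ll1/M$. Let $s\in\mathcal{S}$.

By \eqref{eq:decay}, a term of \eqref{eq:F} with $\xi_n>1$ is $O(nM\exp(-ctn/M^4))$ for some $c>0$, so the sum of these terms tends to zero. For $\xi_n<1$ we apply \eqref{eq:osc} and Taylor's formula, using $\xi H'(\xi)=-\sqrt{1-\xi^2}$. This gives
$$
\kappa\big(\xi_n(1+w_2/t)\big)=\eta_n^{-1/2}\sin(\theta_n-\eta_nw_2)+O(M^4/t),\qquad\theta_n:=\frac\pi4+tH(\xi_n).
$$
Also $\sum_{\xi_n<1}|\lambda(n)|\leq\sqrt{MV}$. Thus $F-\widetilde F\to0$, locally uniformly in $w$ and uniformly in $x$ and $s\in\mathcal{S}$, where
$$
\widetilde F(w):=2\sum_{\xi_n<1}p_n\sin(\theta_n-\eta_nw_2)\cos(2\pi nx-\beta+\xi_nw_1).
$$
It therefore suffices to prove the theorem for $\one_{\mathcal{S}}\widetilde F$.

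\smallskip\noindent
{\sc Independence of the phases.} Fix points $w^{1},\ldots,w^{r}$ and real numbers $a_1,\ldots,a_r$, and write
$$
L:=\sum_ja_j\widetilde F(w^{j})=\sum_{\xi_n<1}\big(b_ne^{i\theta_n}+\overline{b_n}e^{-i\theta_n}\big).
$$
On each interval of $\mathcal{S}$ the range of summation is fixed and $\eta_n^2\geq M^{-2}$. Hence $|b_n|\ll|p_n|$ and $|\partial b_n/\partial s|\ll M^2$ there. Let $L_*$ be the same sum with the $\theta_n$ replaced by independent uniform angles, independent of $(x,s)$.

Fix $m\geq1$ and expand $L^m$. We obtain at most $(2M)^m$ terms of the form
$$
B(x,s)\exp\Big(i\sum c_n\theta_n\Big),\qquad c_n\in\mathbb{Z},\quad\sum|c_n|\leq m,\quad|B|\ll1,\quad|\partial B/\partial s|\ll M^2.
$$
The terms with all $c_n=0$ add up to $\E[L_*^m\mid x,s]$. By Lemma~\ref{lem:vdc} and partial integration, every other term contributes $O(M^{C}t^{-1/m})$ to the average over an interval of $\mathcal{S}$, where $C=C(m,A)$. Since $M=t^{o(1)}$, we conclude that, uniformly in $x$,
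\begin{equation}\label{eq:moments}
\E[\one_{\mathcal{S}}L^m\mid x]=\E[\one_{\mathcal{S}}L_*^m\mid x]+o(1).
\end{equation}

\smallskip\noindent
{\sc Convergence of covariances and moments.} Given $(x,s)$, the variable $L_*$ is a sum of independent symmetric terms of size $O(|p_n|)$. Its cumulants of order $l\geq3$ are thus $O_l(\max|p_n|)$. Its variance is bounded and equals
\begin{multline*}
\sum_{j,l}a_ja_l\sum_np_n^2\cos\big(\eta_n(w_2^j-w_2^l)\big)\\
\times\Big[\cos\big(\xi_n(w_1^j-w_1^l)\big)+\cos\big(4\pi nx-2\beta+\xi_n(w_1^j+w_1^l)\big)\Big].
\end{multline*}
In case (i), the contribution of the second cosine in the bracket has mean square in $x$ at most a constant times $\sum p_n^4\leq\max p_n^2$. By \eqref{eq:weights}, the variance therefore converges in probability to that of $\sum_ja_jG_s(w^j)$. In case (ii) we have $x=\beta=w_1^j=0$, so the bracket equals $2$ and the limiting variance is doubled.

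By bounded convergence and \eqref{eq:moments}, all moments of $\one_{\mathcal{S}}L$ converge to those of the claimed limit. That limit is a mixture of centered normal laws with bounded variances, so it is determined by its moments. Hence the finite-dimensional distributions converge.

\smallskip\noindent
{\sc Tightness.} We have $\Delta\widetilde F+\widetilde F=0$. Interior elliptic estimates give
$$
\|\widetilde F\|^2_{C^1(B(R))}\ll_R\int_{B(R+1)}\widetilde F(w)^2\dd w.
$$
By \eqref{eq:moments} with $m=2$, we have $\E[\one_{\mathcal{S}}\widetilde F(w)^2\mid x]\leq2+o(1)$, uniformly in $x$ and in $w\in B(R+1)$. Tightness in both cases follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Nodal domains in the cusp}\label{sec:domains}

Recall that $\{y>1\}/\mathbb{Z}$ embeds in $\X$.

\subsection{Every form: a superlinear lower bound}

\begin{theorem}\label{thm:main}
There are absolute constants $\delta,c,Q_0>0$ with the following property. For every Hecke--Maass cusp form and every $Q\in[Q_0,t^\delta]$, there is $M\in[Q,Q^{19}]$ such that the band $Y/2<y<3Y$ contains at least $ctM$ split nodal domains of diameter at most $200/t$. In particular,
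$$
N(\phi)\gg t^{1+\delta}.
$$
\end{theorem}

\begin{proof}
The last assertion follows from the first with $Q=t^\delta$. Suppose that the first assertion is false. Then for each large $j$ it fails with $\delta=c=1/j$ and $Q_0=j$, for some form $\phi_j$ and some $Q_j\in[j,t_j^{1/j}]$. Let $M_j$ be given by Lemma~\ref{lem:peak}. The sequence $(\phi_j,M_j)$ is admissible. Passing to a subsequence, we may assume that $\mu_{M_j}\Longrightarrow\mu$, and then $\mu([1/32,1/16])>0$. We apply Theorem~\ref{thm:liquid} with $A=2$.

\smallskip\noindent
{\sc Two frequencies.} Choose $u\in[1/32,1/16]$ in the support of $\mu$. For an open interval $E$ about $u$, Lemma~\ref{lem:basic}(ii) gives
$$
0<\mu(E)\leq6\mu(2\overline E)+6\mu(4\overline E).
$$
Shrinking $E$, we find $u'\in\{2u,4u\}$ in the support of $\mu$. For almost every $s\in[1,2]$, the support of $\rho_s$ thus contains $\xi:=su'$ and $\xi':=su$, where
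$$
1/16\leq\xi\leq1/2,\qquad\xi'/\xi\in\{1/2,1/4\}.
$$
Put $\eta=\sqrt{1-\xi^2}$ and $\eta'=\sqrt{1-\xi'^2}$. Then $1<\eta'/\eta\leq2/\sqrt3$.

\smallskip\noindent
{\sc The barrier.} Let $\mathcal{U}$ be the set of $g\in C(\R^2)$ such that $g(0)>0$ and $g<0$ on the boundary of some open set $O$ with $0\in O\subset B(60)$. The set $\mathcal{U}$ is open. Consider
$$
g_\varepsilon(w):=\cos(\xi w_1)\cos(\eta w_2)+\varepsilon\cos(\xi'w_1)\cos(\eta'w_2)
$$
and the rhombus $O=\{\xi|w_1|+\eta|w_2|<\pi\}$, which lies in $B(60)$.

On $\partial O$ we have $g_0=-\cos^2(\xi w_1)\leq0$, with equality only at the four points $(\pm\pi/(2\xi),\pm\pi/(2\eta))$. At all four, the coefficient of $\varepsilon$ equals
$$
\cos\Big(\frac{\pi\xi'}{2\xi}\Big)\cos\Big(\frac{\pi\eta'}{2\eta}\Big)<0.
$$
By compactness, $g_\varepsilon<0$ on $\partial O$ for small $\varepsilon>0$, and so $g_\varepsilon\in\mathcal{U}$. Lemma~\ref{lem:support} yields $\Prob\{G_s\in\mathcal{U}\}>0$ for almost every $s$. Thus $p:=\Prob\{G\in\mathcal{U}\}>0$, and Theorem~\ref{thm:liquid}(i) gives
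$$
\liminf\Prob\{F\in\mathcal{U}\}\geq p.
$$

\smallskip\noindent
{\sc Counting.} If $F\in\mathcal{U}$, then the component of $z$ in $\{\phi\neq0\}\subset\HH$ lies in the Euclidean disk of radius $60y/t\leq60/(\pi M)$ about $z$. This disk embeds in $\X$, and with probability $1-o(1)$ it avoids $\mathcal{L}$. In that case $z$ lies in a split nodal domain contained in $Y/2<y<3Y$, with diameter at most $200/t$ and area $O(t^{-2})$.

The band $Y\leq y\leq2Y$ has area $1/(2Y)$. For large $j$ such domains therefore cover an area of at least $p/(4Y)$, and their number is $\gg pt^2/Y=2\pi ptM$. This exceeds $tM/j$ for large $j$, a contradiction.
\end{proof}

\subsection{Almost all forms: the quadratic law}
Let $N(\phi;Y)$ be the number of nodal domains contained in $\mathcal{C}_Y:=\{y>Y\}/\mathbb{Z}$.

\begin{theorem}\label{thm:BS}
Let $(\phi,M)$ be an admissible sequence such that $\mu_M$ tends to the uniform distribution on $[0,2]$. Then $F\Longrightarrow W$ for every fixed $A>1$, and
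$$
N(\phi;Y)\sim\nu\,\frac{t^2}{Y}.
$$
\end{theorem}

Together with Lemma~\ref{lem:typical}, this gives the following.

\begin{corollary}[The random wave model in the cusp]\label{cor:BS}
Let $M=M(T)\to\infty$ with $\log M=o(\log T)$. The conclusions of Theorem~\ref{thm:BS} hold as $T\to\infty$ for all forms with $T<t\leq2T$ outside a set of $o(T^2)$ forms.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:BS}]
Here $\rho_s({\rm d}\xi)=\frac2\pi(1-\xi^2)^{-1/2}\dd\xi$ for all $s$, so \eqref{eq:cov} equals $J_0(|w|)$. The first claim is thus a case of Theorem~\ref{thm:liquid}.

Let $D$ be the nodal domain of $W$ containing $0$. We first check that
\begin{equation}\label{eq:nu2}
\E\big[|D|^{-1}\big]=\E\big[\one_{\{D\text{ bounded}\}}|D|^{-1}\big]=\nu.
\end{equation}
By stationarity, $\pi R^2$ times either expectation is the mean of $\sum|D'\cap B(R)|/|D'|$, where $D'$ runs over all nodal domains, or over all bounded ones. Both sums lie between $N_R$ and $N_R+Z_R+1$, where $Z_R$ is the number of zeros of $W$ on $\partial B(R)$. The Kac--Rice formula gives $\E Z_R\ll R$, and \eqref{eq:nu2} follows from \eqref{eq:nu}.

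For $g\in C(\R^2)$ with $g(0)\neq0$, let $D_R(g)$ be the component of $0$ in $\{g\neq0\}\cap B(R)$, and put
$$
a_R^+(g):=\min\big(3,|D_R(g)|^{-1}\big),\qquad a_R^-(g):=\one_{\{\overline{D_R(g)}\subset B(R)\}}|D_R(g)|^{-1}.
$$
If $g(0)=0$, put $a_R^+=3$ and $a_R^-=0$.

Almost surely $W(0)\neq0$ and $W$ has no singular zeros, by Bulinskaya's lemma (see \cite{NS2}). Every compact subset of $D_R(W)$ lies in $D_R(g)$ when $g$ is close to $W$. Hence $a_R^+$ is upper semicontinuous at $W$. If $\overline{D_R(W)}\subset B(R)$, then $W$ changes sign across the smooth boundary of this domain. For $g$ close to $W$, the set $D_R(g)$ then lies in any prescribed neighborhood of $\overline{D_R(W)}$. Hence $a_R^-$ is lower semicontinuous at $W$. It follows that
\begin{equation}\label{eq:semi}
\limsup\E a_R^+(F)\leq\E a_R^+(W),\qquad\liminf\E a_R^-(F)\geq\E a_R^-(W).
\end{equation}

Let $\Omega(z)$ be the nodal domain of $\phi$ containing $z$. Then $N(\phi;Y)$ is the integral over $\mathcal{C}_Y$ of
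$$
I(z):=\one_{\{\Omega(z)\subset\mathcal{C}_Y\}}|\Omega(z)|^{-1}
$$
with respect to hyperbolic area. By Lemma~\ref{lem:area}, $I\leq3t^2$. Thus the region $y>AY$ contributes at most $3t^2/(AY)$.

For $Y\leq y\leq AY$, the map $w\mapsto z+yw/t$ embeds $B(R)$ in $\X$ and multiplies areas by $(1+o(1))t^{-2}$. Consequently
$$
(1-o(1))\,t^2a_R^-(F)\,\one_{\{y>Y(1+2R/t)\}}\leq I(z)\leq(1+o(1))\,t^2a_R^+(F).
$$
The indicator can be ignored in the limit, since it equals one with probability $1-o(1)$ and $a_R^-$ may be truncated at any fixed level. The band has area $(1-1/A)/Y$. Integrating and using \eqref{eq:semi}, we see that every limit point of $N(\phi;Y)Y/t^2$ lies between
$$
(1-1/A)\,\E a_R^-(W)\qquad\text{and}\qquad\E a_R^+(W)+3/A.
$$
Let $R\to\infty$ and then $A\to\infty$. By \eqref{eq:nu2}, the left side tends to $\nu$ and the right side to a limit at most $\nu$.
\end{proof}

\section{Zeros on the line of symmetry}\label{sec:line}

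\begin{theorem}\label{thm:inert}
For every even Hecke--Maass cusp form with $t$ sufficiently large, each of the following is $\asymp t\log t$: the number of sign changes of $\phi(iy)$ on $y\geq1$, the number of zeros of $\phi$ on $\mathcal{L}$, and the number of inert nodal domains.
\end{theorem}

Combining this with Theorem~\ref{thm:main}, we obtain the following.

\begin{corollary}[Almost all nodal domains are split]
The proportion of inert domains among all nodal domains of an even form is $O(t^{-\delta}\log t)$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:inert}]
If $\phi$ has $m$ zeros on $\mathcal{L}$, there are at most $m+2$ inert domains. If $\phi(iy)$ has $n$ sign changes on $y\geq1$, there are at least $n/2$ inert domains. The latter is the topological argument of \cite[\S2]{GRS1}: the quotient of $\X$ by the reflection is a disk bounded by $\mathcal{L}$, so the nodal domains induce a non-crossing partition of $n+1$ boundary points with alternating signs. It remains to show that $n\gg t\log t$ and $m\ll t\log t$.

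\smallskip\noindent
{\sc Lower bound.} We claim that there are absolute constants $c,\delta_1,M_0>0$ such that $\phi(iy)$ has at least $ct$ sign changes in $[Y,3Y]$ whenever
\begin{equation}\label{eq:doubling}
M_0\leq M\leq t^{\delta_1}\qquad\text{and}\qquad S(2M)\leq512\,S(M/4).
\end{equation}
If not, there is an admissible sequence along which the number of these sign changes is $o(t)$, and $\mu_M\Longrightarrow\mu$ with $\mu([0,1/4])\geq1/512$.

Take $A=2$. For almost every $s$, the support of $\rho_s$ contains some $\xi\leq1/2$. The function $\cos(\sqrt{1-\xi^2}\,w_2)$ takes both signs on $[0,4]$, and this is an open condition. By Lemma~\ref{lem:support} and Theorem~\ref{thm:liquid}(ii), the probability that $F(0,\cdot)$ takes both signs on $[0,4]$ is bounded away from zero. On this event $\phi(i\,\cdot)$ has a sign change in $[y,y(1+4/t)]$. A single sign change accounts for a set of $s$ of measure $O(1/t)$. There are thus $\gg t$ sign changes in $[Y,3Y]$, a contradiction. This proves the claim.

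Now consider $M=4\cdot8^j$ for $0\leq j<J$, where $J$ is maximal with $4\cdot8^J\leq t^{\delta_1}$. The ratios $S(8^{j+1})/S(8^j)$ are at least $1$, and their product is $S(8^J)\ll8^{5J/4}$. So at most $5J/12+O(1)$ of them exceed $512=8^3$. Hence $\gg\log t$ of these values of $M$ satisfy \eqref{eq:doubling}. The corresponding intervals $[Y,3Y]$ are disjoint, and $n\gg t\log t$ follows.

\smallskip\noindent
{\sc Upper bound.} Let $x_0\in\{0,1/2\}$ and $h(y):=\phi(x_0+iy)/\sqrt y$. By \eqref{eq:L}, it suffices to count the zeros of $h$ on $[1/2,\infty)$. The formula $K_{it}(\zeta)=\int_0^\infty e^{-\zeta\cosh v}\cos(tv)\dd v$ gives $|K_{it}(\zeta)|\leq K_0({\rm Re}\,\zeta)$. Hence $h$ is holomorphic and $O(1)$ in ${\rm Re}\,y\geq1/8$. Likewise $\phi\ll1$ on the fundamental domain, and so on $\HH$.

The function $P(\zeta)=\sqrt\zeta K_{it}(\zeta)$ tends to zero at infinity and satisfies $P''=(1-\Lambda/\zeta^2)P$. By the maximum principle, $|P(\zeta+v)|\leq e^{-v/2}|P(\zeta)|$ for $\zeta\geq2\pi t$ and $v\geq0$. In particular $P$ has no zeros in that range. The first term of \eqref{eq:fourier} therefore dominates for $y\geq t$, and $h$ has no zeros there.

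Next let $1/2\leq Z\leq t/20$. The function
$$
U(\zeta,v):=\phi(x_0+Z\zeta)\,e^{\sqrt\Lambda v}
$$
is harmonic on $\HH\times\R$. It is even in ${\rm Re}\,\zeta$, so its normal derivative vanishes on $\Sigma=\{i\tau:1\leq\tau\leq2\}\times[-1,1]$. Let
$$
K=\{1\leq{\rm Re}\,\zeta\leq3,\ 1\leq{\rm Im}\,\zeta\leq2\}\times\{0\}.
$$
We use the interior H\"older stability of the Cauchy problem \cite[Theorem 1.7]{ARRV}, with interior estimates and interpolation to pass to supremum norms. It provides a compact set $K'$ and constants $C>0$, $\alpha\in(0,1)$, independent of $U$, such that
$$
\sup_K|U|\leq C\Big(\sup_{K'}|U|\Big)^{1-\alpha}\Big(\sup_\Sigma|U|\Big)^{\alpha}.
$$
The set $K$ covers a full period in $x$ at each height in $[Z,2Z]$. Taking the first Fourier coefficient and using \eqref{eq:osc}, we get
$$
\sup_K|U|\gg\max_{Z\leq y\leq2Z}|K_{it}(2\pi y)|\gg e^{-2t}.
$$
Since $\sup_{K'}|U|\leq e^{O(t)}$, it follows that $\max_{[Z,2Z]}|h|\geq e^{-O(t)}$. Jensen's formula in the half-plane ${\rm Re}\,y>Z/4$ now shows that $h$ has $O(t)$ zeros in $[Z,20Z]$. Finally, $O(\log t)$ such intervals cover $[1/2,t]$.
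\end{proof}

\appendix
\section{Auxiliary results}

For $0<\xi<1$ put $H(\xi):={\rm arccosh}(1/\xi)-\sqrt{1-\xi^2}$. We use two classical estimates for the Bessel function; see \cite{Balogh,BST} and \cite[\S3]{GRS1}. For $t\geq1$, $0<\xi<1$ and $t(1-\xi)^{3/2}\geq1$,
\begin{equation}\label{eq:osc}
\kappa(\xi)=(1-\xi^2)^{-1/4}\Big\{\sin\Big(\frac\pi4+tH(\xi)\Big)+O\big(t^{-1}(1-\xi)^{-3/2}\big)\Big\}.
\end{equation}
For $t\geq1$ and $\xi>1$,
\begin{equation}\label{eq:decay}
|\kappa(\xi)|\ll(\xi^2-1)^{-1/4}\exp\Big(-t\int_1^\xi\sqrt{1-v^{-2}}\dd v\Big).
\end{equation}

\begin{lemma}\label{lem:vdc}
Fix $m\geq1$ and $A>1$. Let $1\leq n_1<\cdots<n_r\leq M$ be integers, where $r\geq1$, and let $c_1,\ldots,c_r$ be nonzero integers with $\sum|c_l|\leq m$. Let $I\subset[1,A]$ be an interval on which $n_rs/M\leq1-M^{-2}$. Then, for $t\geq1$ and some $C=C(m,A)$,
$$
\Big|\int_I\exp\Big(it\sum_lc_lH(n_ls/M)\Big)\dd s\Big|\leq CM^Ct^{-1/m}.
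$$
\end{lemma}
\begin{proof}
Put $q=s^2$, $b_l=n_l^2/M^2$ and $\psi(q)=\sum c_lH(\sqrt{b_lq})$. Then
$$
g(q):=-2q\psi'(q)=\sum_ld_l,\qquad d_l:=c_l\sqrt{1-b_lq}.
$$
For $j\geq0$ we have $g^{(j)}(q)=\gamma_j\sum_ld_l\omega_l^j$, where $\omega_l=b_l/(1-b_lq)$ and the $\gamma_j$ are nonzero absolute constants. Our assumptions give
$$
|d_l|\geq M^{-1},\qquad0<\omega_l\leq M^2,\qquad|\omega_l-\omega_{l'}|\geq|b_l-b_{l'}|\geq M^{-2}\quad(l\neq l').
$$
The polynomial $P(\omega)=\prod_{l\geq2}(\omega-\omega_l)$ has coefficients $O(M^{2r-2})$. Therefore
$$
M^{1-2r}\leq|d_1P(\omega_1)|=\Big|\sum_ld_lP(\omega_l)\Big|\ll M^{2r-2}\max_{0\leq j<r}|g^{(j)}(q)|.
$$
Since $r\leq m$, this yields $\max_{1\leq j\leq m}|\psi^{(j)}(q)|\gg M^{-4m}$ at every point. On the other hand, $\psi^{(j)}\ll M^{2m+2}$ for $1\leq j\leq m+1$.

We can thus split the range of $q$ into $O(M^{6m+2})$ intervals, on each of which $|\psi^{(j)}|\gg M^{-4m}$ for a single $j\in\{1,\ldots,m\}$. On each interval we integrate by parts if $j=1$, and apply van der Corput's lemma \cite[Ch.~VIII, \S1.2]{Stein} if $j\geq2$. In either case the integral is $O(M^{O(m)}t^{-1/m})$.
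\end{proof}

\begin{lemma}\label{lem:support}
Let $g$ be a finite real linear combination of the functions
$$
\cos(\xi w_1)\cos\big(\sqrt{1-\xi^2}\,w_2\big)
$$
with $\xi$ in the support of $\rho_s$. Then $G_s$ lies in any given neighborhood of $g$ in $C(\R^2)$ with positive probability.
\end{lemma}
\begin{proof}
The support of a centered Gaussian measure is the closure of its Cameron--Martin space \cite[Theorem 3.6.1]{Bogachev}. For $G_s$, this linear space contains the average of the displayed function with respect to $\rho_s$ over any interval $E$ with $\rho_s(E)>0$. Now let $E$ shrink to a point of the support.
\end{proof}

\begin{lemma}\label{lem:area}
If $Y\geq1$, then every nodal domain $\Omega\subset\mathcal{C}_Y$ satisfies $|\Omega|\geq1/(2\Lambda)$.
\end{lemma}
\begin{proof}
Let $u=\phi^2\one_\Omega$. Since $\phi$ has mean zero on every closed horocycle, $u$ vanishes somewhere on each of them. It also vanishes at height $Y$. Hence
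$$
\frac{u(x,y)}{y}\leq\frac1y\int_0^1|u_x(x',y)|\dd x',\qquad\frac{u(x,y)}{y}\leq\int_Y^\infty|u_y(x,y')|\frac{{\rm d}y'}{y'}.
$$
Multiply these inequalities and integrate over $\mathcal{C}_Y$. Put $E=\int_\Omega\phi^2y^{-2}\dd x\dd y$. Green's formula gives $\int_\Omega(\phi_x^2+\phi_y^2)\dd x\dd y=\Lambda E$, so by the Cauchy--Schwarz inequality
$$
\int_\Omega\phi^4\frac{{\rm d}x\dd y}{y^2}\leq4\int_\Omega|\phi\phi_x|\frac{{\rm d}x\dd y}{y}\int_\Omega|\phi\phi_y|\frac{{\rm d}x\dd y}{y}\leq2\Lambda E^2.
$$
The left-hand side is at least $E^2/|\Omega|$, which proves the claim.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARRV} G.~Alessandrini, L.~Rondi, E.~Rosset and S.~Vessella, The stability for the Cauchy problem for elliptic equations, \emph{Inverse Problems} 25 (2009), 123004.
\bibitem{Balogh} C.~B.~Balogh, Asymptotic expansions of the modified Bessel function of the third kind of imaginary order, \emph{SIAM J. Appl. Math.} 15 (1967), 1315--1323.
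\bibitem{Berry} M.~V.~Berry, Regular and irregular semiclassical wavefunctions, \emph{J. Phys. A} 10 (1977), 2083--2091.
\bibitem{Bogachev} V.~I.~Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem{BS} E.~Bogomolny and C.~Schmit, Percolation model for nodal domains of chaotic wave functions, \emph{Phys. Rev. Lett.} 88 (2002), 114102.
\bibitem{BST} A.~R.~Booker, A.~Str\"ombergsson and H.~Then, Bounds and algorithms for the $K$-Bessel function of imaginary order, \emph{LMS J. Comput. Math.} 16 (2013), 78--108.
\bibitem{Bourgain} J.~Bourgain, On toral eigenfunctions and the random wave model, \emph{Israel J. Math.} 201 (2014), 611--630.
\bibitem{BW} J.~Buckley and I.~Wigman, On the number of nodal domains of toral eigenfunctions, \emph{Ann. Henri Poincar\'e} 17 (2016), 3027--3062.
\bibitem{DI} J.-M.~Deshouillers and H.~Iwaniec, Kloosterman sums and Fourier coefficients of cusp forms, \emph{Invent. Math.} 70 (1982), 219--288.
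\bibitem{GRS1} A.~Ghosh, A.~Reznikov and P.~Sarnak, Nodal domains of Maass forms I, \emph{Geom. Funct. Anal.} 23 (2013), 1515--1568.
\bibitem{GRS2} A.~Ghosh, A.~Reznikov and P.~Sarnak, Nodal domains of Maass forms II, \emph{Amer. J. Math.} 139 (2017), 1395--1447.
\bibitem{HR} D.~A.~Hejhal and B.~N.~Rackner, On the topography of Maass waveforms for ${\rm PSL}(2,\mathbb{Z})$, \emph{Experiment. Math.} 1 (1992), 275--305.
\bibitem{Ingremeau} M.~Ingremeau, Local weak limits of Laplace eigenfunctions, \emph{Tunis. J. Math.} 3 (2021), 481--515.
\bibitem{JJ} S.~U.~Jang and J.~Jung, Quantum unique ergodicity and the number of nodal domains of eigenfunctions, \emph{J. Amer. Math. Soc.} 31 (2018), 303--318.
\bibitem{Jung} J.~Jung, Quantitative quantum ergodicity and the nodal domains of Hecke--Maass cusp forms, \emph{Comm. Math. Phys.} 348 (2016), 603--653.
\bibitem{KKM} Z.~Kabluchko, B.~Khoruzhenko and A.~Marynych, On the distribution patterns of zeros for random polynomials with regularly varying coefficients, arXiv:2511.12302.
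\bibitem{Ki} H.~Ki, $L^4$-norms and sign changes of Maass forms, preprint, 2023.
\bibitem{KS} H.~H.~Kim, Functoriality for the exterior square of ${\rm GL}_4$ and the symmetric fourth of ${\rm GL}_2$, with Appendix 2 by H.~H.~Kim and P.~Sarnak, \emph{J. Amer. Math. Soc.} 16 (2003), 139--183.
\bibitem{KW} P.~Kurlberg and I.~Wigman, Variation of the Nazarov--Sodin constant for random plane waves and arithmetic random waves, \emph{Adv. Math.} 330 (2018), 516--552.
\bibitem{Luo} W.~Luo, Values of symmetric square $L$-functions at $1$, \emph{J. Reine Angew. Math.} 506 (1999), 215--235.
\bibitem{NS1} F.~Nazarov and M.~Sodin, On the number of nodal domains of random spherical harmonics, \emph{Amer. J. Math.} 131 (2009), 1337--1357.
\bibitem{NS2} F.~Nazarov and M.~Sodin, Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions, \emph{Zh. Mat. Fiz. Anal. Geom.} 12 (2016), 205--278.
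\bibitem{Stein} E.~M.~Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.
\bibitem{TZ} J.~A.~Toth and S.~Zelditch, Counting nodal lines which touch the boundary of an analytic domain, \emph{J. Differential Geom.} 81 (2009), 649--686.
\end{thebibliography}

\end{document}
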